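\documentclass{amsart}
\allowdisplaybreaks[4]
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\ra}{\rightarrow}
\newcommand{\del}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\sig}{\sigma}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{theorem}{section}
\numberwithin{lem}{section}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\title[Becker-D\"oring Model]{On the time scales of coarsening and selection for the Becker-D\"oring Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
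We determine when, and in what form, the LSW theory of coarsening becomes valid for the Becker-D\"oring equations started from pure monomers at small supersaturation. Let $J$ be the nucleation rate. Up to explicit logarithmic factors, the nucleated clusters keep a single common size until time $J^{-3/5}$. They then coarsen according to the non-smooth self-similar LSW solution with parameter $\beta=1/2$. At time $J^{-4/5}$ diffusion in cluster size takes effect and selects the smooth $\beta=1$ solution, which we show is followed up to time $1/J$. The coarsening constant changes at this transition from $25/216$ to $4/27$.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we study the Becker-D\"oring (BD) model \cite{bd} for a slightly supersaturated vapor which initially consists of monomers. The densities $c_\ell(t)$ of clusters of volume $\ell$ satisfy
\begin{align}
\frac{dc_\ell}{dt} \ &= \ J_{\ell-1}-J_\ell, \quad \ell\ge2, \qquad J_\ell=a_\ell c_1c_\ell-b_{\ell+1}c_{\ell+1}, \label{A1}\\
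\sum_{\ell\ge1}\ell c_\ell(t) \ &= \ \rho . \label{B1}
\end{align}
The rates and the initial data are
\be \label{C1}
a_\ell=\ell^{1/3}, \quad b_\ell=z_s\ell^{1/3}+1, \qquad c_1(0)=\rho, \quad c_\ell(0)=0 \ \text{ for } \ell\ge2,
\ee
where $z_s>0$ is arbitrary. These are the rates for diffusion limited growth in three dimensions \cite{p2}, with two constants removed by scaling. There is a unique global solution \cite{bcp}. The equilibria are $e_\ell(\zeta)=Q_\ell\zeta^\ell$, where $Q_1=1$ and $Q_{\ell+1}=a_\ell Q_\ell/b_{\ell+1}$, and the largest finite equilibrium mass is $\rho_s=\sum\ell e_\ell(z_s)$. If $m=\rho-\rho_s>0$, the excess mass $m$ escapes to ever larger clusters \cite{bcp}. We write $u(t)=c_1(t)-z_s$ for the supersaturation.

Penrose \cite{p2} argued that the large clusters obey the Lifschitz-Slyozov-Wagner (LSW) model \cite{ls,w}. If $w(x,t)$ is the number of clusters larger than $x$, this model is
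\be \label{D1}
\frac{\pa w}{\pa t}+\left[\theta(t)x^{1/3}-1\right]\frac{\pa w}{\pa x} \ = \ 0, \qquad \int_0^\infty w(x,t)\,dx \ = \ 1 .
\ee
For each $k\ge2$ it has a self-similar solution $\theta(t)^{-3}=k^2t/(k+1)^3$, $w(x,t)=(k/t)W_k(kx/t)$. Here $W_k$ has integral $1$, vanishes for $x\ge1$, and
\be \label{E1}
W_k(x) \ = \ W_k(0)\exp\left[-\int_0^x\frac{dx'}{k+x'-(k+1)x'^{1/3}}\right], \quad 0\le x<1 .
\ee
The parameter used in \cite{cd1,cd2} is $\beta=3/(k+1)$. The function $W_2$ is the smooth profile of \cite{ls,w}. The function $W_5$ vanishes linearly at $x=1$, so its density has a jump there. Within the LSW model the large time behavior depends on the tail of the data \cite{np}. It has been argued \cite{vel,meer,rz} that diffusion in cluster size, which is present in (\ref{A1}), selects $W_2$. Conlon and Dabkowski \cite{cd2} prove this for the diffusive Carr-Penrose model. They also draw attention to the problem of finding the time scale on which the LSW evolution starts to describe the BD model.

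We solve this problem for the data (\ref{C1}) as $\rho\downarrow\rho_s$, and we find the time at which selection occurs. Define the metastable supersaturation $\del$, the nucleation rate $J$ and a constant $\chi$ by
\be \label{F1}
\sum_{\ell\le1/m}\ell e_\ell(z_s+\del)=\rho, \qquad \frac1J=\sum_{\ell\ge1}\frac{1}{a_\ell Q_\ell(z_s+\del)^{\ell+1}}, \qquad \chi=\sum_{\ell\ge1}\ell^2Q_\ell z_s^{\ell-1}.
\ee
Then $\del\sim m/\chi$ and $\log(1/J)\sim1/(2z_s\del^2)$. Let $j$ be the solution of the Volterra equation
\be \label{G1}
j(\tau) \ = \ \exp\left[-\int_0^\tau(\tau-\sig)^{3/2}j(\sig)\,d\sig\right], \quad \tau\ge0 .
\ee
It is positive, decreasing and integrable. Put $\cN(\tau)=\int_0^\tau j$ for $\tau\ge0$, and $\cN(\tau)=0$ for $\tau<0$. We define
\be \label{H1}
J\left(\tfrac23\del\right)^{3/2}T_1^{5/2}=\chi z_s\del^3, \quad N_0=\cN(\infty)JT_1, \quad T_2=\frac{m}{N_0}, \quad T_3=(\del T_2)^{4/3}.
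\ee
The times $T_1,T_2,T_3$ are of order $\del^{3/5}J^{-2/5}$, $\del^{2/5}J^{-3/5}$ and $\del^{28/15}J^{-4/5}$.

\begin{theorem}
Let $c_\ell(t)$ be the solution to (\ref{A1})-(\ref{C1}). Fix $\nu\in(0,1)$, and let $\rho\downarrow\rho_s$ with $t=t(\rho)\le1/J$.

(a) If $J^{-1/2}\le t\le(4-\nu)T_2\log(1/\del)$, then
\[
u(t)^3T_2\ra1, \qquad \frac1m\sum_{|\ell/T_2-1|\le\nu}\ell c_\ell(t)\ra1 .
\]
If $t\ge(4+\nu)T_2\log(1/\del)$, then $u(t)^3T_2\ra0$.

(b) If $t/[T_2\log(1/\del)]\ra\infty$ and $t/T_3\ra0$, then with $k=5$,
\be \label{I1}
\frac{1}{t\,u(t)^3}\ra\frac{k^2}{(k+1)^3}, \qquad \frac{t}{km}\sum_{\ell\ge xt/k}c_\ell(t)\ra W_k(x) \quad\text{for all } x>0 .
\ee

(c) If $t/T_3\ra\infty$, then (\ref{I1}) holds with $k=2$.
\end{theorem}

The mechanism is as follows. About $N_0$ clusters nucleate during a time of order $T_1$. Nucleation starts abruptly, so their size distribution has a sharp front. They absorb the excess mass and reach the size $T_2$, with relative spread $\del^{4/3}$. This state is unstable and breaks up at time $4T_2\log(1/\del)$. The front then forces convergence to $W_5$. However, while the clusters wait at size $T_2$, diffusion rounds off the front over a width $T_2^{2/3}$. The rounded part contains about $m/T_3$ clusters. After time $T_3$ these are the only survivors, and their Gaussian tail leads to $W_2$.

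The closest earlier work is that of Farjoun and Neu \cite{fn1,fn2}. They formally derived an equation of the type (\ref{G1}) and the scales $T_1,T_2$, and found that the discontinuous self-similar solution emerges, in conflict with \cite{ls}. Theorem 1.1 proves their picture, and shows that the conflict ends at time $T_3$. We have not found this scale in the literature. On the rigorous side, Penrose \cite{p1} constructed metastable solutions with exponentially long lifetime. Niethammer \cite{niet} and Schlichting \cite{sc} derived the LSW model on a fixed macroscopic time interval, from data whose excess mass is already in large clusters. Conlon \cite{c1} proved convergence on fixed intervals for a diffusive LSW model. For the LSW model itself, convergence to the solutions with $\beta<1$ is proved in \cite{nv1,cd1}, and a local result for $\beta=1$ in \cite{nv2}.

Theorem 1.1 stops at time $1/J$, and it makes no claim about $t\ra\infty$ with $\rho$ fixed. We also do not prove that the transition at time $T_3$ has a unique limiting shape.

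In $\S2$ we show that the small clusters stay in equilibrium with the monomers. In $\S3$ we find the size distribution produced by nucleation. In $\S4$ we prove that the later effect of diffusion amounts to a single Gaussian convolution of this distribution. The interval in Theorem 1.1 contains an unbounded number of doubling times, so continuous dependence for (\ref{D1}) is not enough. Instead we classify in $\S5$, by a maximum principle, the solutions of (\ref{D1}) on $0<t<\infty$ which can arise as limits. The proof is completed in $\S6$.

\section{Quasi-equilibrium of the small clusters}
All limits are as $\rho\downarrow\rho_s$. Constants $C,c>0$ depend only on $z_s$ and on parameters declared to be fixed. We write $f\asymp g$ if $cg\le f\le Cg$. We write $f\lessapprox g$ if $f\le J^{-o(1)}g$, and $f\approx g$ if $f\lessapprox g\lessapprox f$. Thus every power of $\del$ is $\approx1$. Set
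\[
K=\lfloor\del^{-3}\rfloor, \qquad K'=\lfloor J^{-0.01}\rfloor, \qquad t_0=K^{16}, \qquad \mu(v)=\sum_{\ell\le K}\ell e_\ell(z_s+v).
\]
From the identity
\be \label{A2}
\frac{a_\ell e_\ell(\zeta)}{a_{\ell-1}e_{\ell-1}(\zeta)} \ = \ \frac{\zeta}{z_s+\ell^{-1/3}}
\ee
we see that $e_\ell(\zeta)\le C\exp(-c\ell^{2/3})$ for $\ell\le K$, $\zeta\le z_s+\del$, and that $e_K(z_s+\del)\approx J$. It follows that $\mu'=\chi+o(1)$ on $[-2\del,\del]$, that $\mu(0)=\rho_s+o(\del^3)$, and that $\rho\le\mu(\del)\le\rho+o(\del^3)$.

If $c_1(\cdot)$ is regarded as given then (\ref{A1}) is linear, and $c_\ell(t)$, $\ell\ge2$, is the expected number of clusters of size $\ell$ in the following system. Clusters are born with size $2$ at rate $c_1(t)^2$. Their sizes $X_t$ are independent chains which jump up at rate $a_\ell c_1(t)$ and down at rate $b_\ell$. A cluster dies on reaching size $1$. The drift of $X_t$ is
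\be \label{B2}
V(x,t) \ = \ u(t)x^{1/3}-1 .
\ee
The chains can be coupled monotonically in the starting point and in $c_1(\cdot)$. The words number and mass will always refer to expectations.

We only consider times up to $J^{-1.1}$. A family of clusters is {\it negligible} if its number is $O(J^{25})$. Since $c_1\le\rho$ we have $E[X_t^2]\le J^{-4}$, so the mass of such a family is $O(J^9)$ by the Schwarz inequality. An event holds {\it with high probability} if it fails with probability $O(J^{30})$. The clusters for which it fails are then negligible. Let $Y$ be a martingale with $Y_0=0$, jumps at most $1$ and predictable quadratic variation at most $v$. Freedman's inequality \cite{fr} states that $P(\sup|Y|\ge a)\le2\exp[-a^2/2(v+a)]$. Hence
\be \label{C2}
\sup|Y| \ \lessapprox \ 1+\sqrt v \quad\text{outside an event of probability } 2\exp(-c\del^{-3}).
\ee

A living cluster is {\it small} if its size has never exceeded $K$. It is {\it large} if its size has at some time reached $K'$, and otherwise it is {\it transitional}. We denote by $N,R,\cM$ the sums of $1,X^{1/3},X$ over the large clusters. We denote by $n(t)$ the number which have become large by time $t$, including those which have since died.

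Let $t^\sharp\le J^{-1.1}$ be the largest time up to which the clusters that are not small have number at most $J^{0.59}$ and mass at most $2m$. We work with $t\le t^\sharp$ until it is shown in $\S4$ that $t^\sharp=J^{-1.1}$. If a probability refers to later times, $c_1$ is frozen at its value at $t^\sharp$.

The first lemma is an entropy-dissipation inequality in the spirit of \cite{jn,cel}.

\begin{lem}
Let $\ga_1,\dots,\ga_K\ge0$ satisfy $\sum\ell\ga_\ell=\mu(v)\le\rho$ with $-2\del\le v\le\del$. Put $\bar\ga_\ell=e_\ell(z_s+v)$ and
\[
H=\sum_{\ell\le K}\left[\ga_\ell\log\frac{\ga_\ell}{\bar\ga_\ell}-\ga_\ell+\bar\ga_\ell\right], \qquad D=\sum_{\ell<K}\left(\sqrt{a_\ell\ga_1\ga_\ell}-\sqrt{b_{\ell+1}\ga_{\ell+1}}\right)^2 .
\]
Then $H\le CK^{14}D$. Also for $1\le k\le K$,
\be \label{D2}
\ga_1-\bar\ga_1 \ \le \ Ck^3\sqrt D+C\exp(-ck^{2/3}),
\ee
and the last term may be omitted when $k=K$.
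\end{lem}
\begin{proof}
We may assume $\ga_1>0$. Put $\zeta=\min(\ga_1,\bar\ga_1)$, so that $a_\ell\zeta\le b_\ell$ for $\ell\le K$. If $E\ge0$, $r_1\le E$ and $\sqrt{b_{\ell+1}}\,r_{\ell+1}\le\sqrt{a_\ell\zeta}\,r_\ell+E$, it follows by induction that $r_\ell\le\ell E$.

We first apply this with $r_\ell=\sqrt{\ga_1e_\ell(\zeta)/\zeta}-\sqrt{\ga_\ell}$ and $E=\sqrt D$. This gives $\ga_\ell\ge\ga_1e_\ell(\zeta)/\zeta-C\ell\sqrt D$. When $\ga_1\ge\bar\ga_1$ we multiply by $\ell$, sum over $\ell\le k$ and compare with $\mu(v)$, to obtain (\ref{D2}).

In particular $\ga_1-\zeta\le CK^3\sqrt D$. We may therefore apply the induction again, with $r_\ell=|\sqrt{\ga_\ell}-\sqrt{e_\ell(\zeta)}|$ and $E=CK^3\sqrt D$. Comparison of masses then yields $0\le\bar\ga_1-\zeta\le CK^6\sqrt D$, whence $\sum(\sqrt{\ga_\ell}-\sqrt{\bar\ga_\ell})^2\le CK^{13}D$. Finally we use $\log(\ga_\ell/\bar\ga_\ell)\le CK$ and
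\be \label{E2}
(\sqrt x-1)^2 \ \le \ x\log x-x+1 \ \le \ C(\sqrt x-1)^2(1+\log_+x).
\ee
\end{proof}

From now on $\ga_1=c_1$, the $\ga_\ell$ with $\ell\ge2$ are the densities of the small clusters, and $v(t)$ is defined by $\mu(v)=\sum\ell\ga_\ell$. By the definition of $t^\sharp$ we have $-2\del\le v\le\del$.

\begin{lem}
For $t,t'\ge t_0$ one has
\be \label{F2}
|u(t)-v(t)|\le J^{0.38}, \qquad |u(t)-u(t')|\le CJ^{0.38}(1+|t-t'|).
\ee
In addition $\int_0^{t_0}(u-\del-\del^{10})_+^2\,dt\le C\log^{12}(1/\del)$.
\end{lem}
\begin{proof}
The $\ga_\ell$ solve the BD system truncated at $K$, with two extra terms. The first is the loss of a monomer and a $K$-cluster at rate $a_K\ga_1\ga_K$. The second is the net rate $\mathcal F$ at which the other clusters release monomers. By H\"older's inequality and the definition of $t^\sharp$ we have $-c_1J^{0.39}\le\mathcal F\le J^{0.39}$. The variation of $v$ does not contribute to $dH/dt$, since $\ga$ and $\bar\ga$ have equal mass. Hence
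\[
\frac{dH}{dt} \ \le \ -4D-a_K\ga_1\ga_K\log\frac{\ga_1\ga_K}{\bar\ga_1\bar\ga_K}+\mathcal F\log\frac{\ga_1}{\bar\ga_1}.
\]
The second term on the RHS is at most $a_K\bar\ga_1\bar\ga_K\lessapprox J$. The third is at most $CJ^{0.39}|\ga_1-\bar\ga_1|\le CJ^{0.39}\sqrt H$. By Lemma 2.1 we conclude that $dH/dt\le-D+J^{0.77}$.

Since $H(0)\le C$, it follows that $\int_0^{t_0}D\,dt\le C$ and that $H\le J^{0.765}$ for $t\ge t_0$. The integral bound now follows from (\ref{D2}) with $k=\lceil\log^2(1/\del)\rceil$. The first inequality of (\ref{F2}) follows from (\ref{E2}), which also gives $\ga_K\le J^{0.76}$. The second then follows from $d\mu(v)/dt=\mathcal F-(K+1)a_K\ga_1\ga_K$.
\end{proof}

Put $\pi_\ell(\zeta)=1/[a_\ell\zeta e_\ell(\zeta)]$ and $I(\zeta)=[\sum_{\ell<K'}\pi_\ell(\zeta)]^{-1}$. By (\ref{A2}) the weights $\pi_\ell(z_s+\del)$ are log concave in $\ell$ and concentrate at $\ell=(1+o(1))K$. Since $\pi_\ell(\zeta)$ is proportional to $\zeta^{-\ell-1}$, we obtain
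\be \label{G2}
\begin{aligned}
I(z_s+\del-y)&=(1+o(1))J\exp(-y/z_s\del^3) &&\text{if } y=O(\del^3),\\
I(z_s+\del-y)&\le CJ\exp(-cy/\del^3) &&\text{if } -J^{0.38}\le y\le\del,\\
I(z_s+y)&\le J^{90} &&\text{if } y\le\del/10 .
\end{aligned}
\ee
For the last line it suffices to keep the term $\ell=1000K$ of the sum.

\begin{proposition}
We have $n(t_0)=O(J^{25})$ and $n(t)\lessapprox J(1+t)$. The transitional clusters have mass at most $J^{0.95}$. For $t\ge J^{-0.05}$,
\be \label{H2}
n(t+J^{-0.1})-n(t) \ = \ (1+o(1))J^{-0.1}I(c_1(t))+O(J^{28}).
\ee
If $U(t)$ is defined by $\mu(U)=\rho-\cM+N$, then for $t\ge t_0$,
\be \label{I2}
u=U+O(J^{0.38}), \qquad \mu'(U)\,dU=(N-uR)\,dt-(K'-1)\,dn .
\ee
\end{proposition}
\begin{proof}
To reach $K'$ by time $t_0$ a cluster needs $K'-2$ upward jumps, which occur at rate at most $\rho K'^{1/3}$. The bound on $n(t_0)$ follows from the Poisson tail.

If the monomer density is a constant $\zeta$, a new cluster reaches size $k$ with probability $\zeta^{-2}[\sum_{\ell<k}\pi_\ell(\zeta)]^{-1}$. For $\zeta=z_s+\del+\del^{10}$ and $k=K+1$ this is $\lessapprox J$. Let $f=(c_1-\zeta)_+$, which vanishes for $t\ge t_0$. Stop the chain when it leaves $[2,K]$. Its law for monomer density $\zeta+f$ has a density with respect to its law for $\zeta$, and the $p$th moment of this density is at most $\exp[C_pK^{1/3}\int f^2dt]$. By Lemma 2.2 this is $J^{-o(1)}$. H\"older's inequality with $p$ large, and monotone coupling, show that every cluster has probability $\lessapprox J$ of exceeding $K$. This gives the bound on $n(t)$.

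Next we claim that a cluster alive at time $t\ge t_0$ is with high probability dead or large by time $t+J^{-0.03}$. Let $\ell_*=\min\{u(t)^{-3},K'\}$, or $\ell_*=K'$ if $u(t)\le0$. Then $(\ell-\ell_*)V(\ell,t)\ge0$ for $\ell\le K'$. By (\ref{F2}) the generator applied to $(\ell-\ell_*)^2$ is at least $1/2$ on $[2,K')$ during a time $4K'^2$. So the chain leaves $[2,K')$ in this time with probability at least $1/2$, and the claim follows by iteration. Hence the transitional clusters have number $\lessapprox J^{0.97}$ and mass at most $J^{0.95}$.

On $[t-J^{-0.03},t+J^{-0.1}]$ the function $c_1$ lies between the constants $c_1(t)\pm CJ^{0.28}$. The corresponding values of $I$ have ratio $1+o(1)$, since $K'J^{0.28}\ra0$. Comparison with these two constant chains, together with the claim, gives (\ref{H2}). Finally, (\ref{I2}) follows from (\ref{F2}) and the identity $d(\cM-N)=(uR-N)\,dt+(K'-1)\,dn$.
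\end{proof}

\section{Nucleation and growth}
Put $t_1=J^{-1/2}$, so $T_1\ll t_1\ll T_2$. For $\sig\ge t_0$ let $x_\sig(t)$ be the solution of $dx/dt=V(x,t)$ with $x_\sig(\sig)=K'$. The {\it front} is the curve $x_f=x_{t_0}$. Note that
\be \label{A3}
\frac{d}{dt}x_\sig^{2/3} \ = \ \frac23\left(u-x_\sig^{-1/3}\right).
\ee

\begin{lem}
Let $t_0\le\sig\le t\le t_1$, and assume that
\be \label{B3}
x_\sig(t')^{2/3} \ \ge \ c\min\{K'^{2/3}+\del(t'-\sig),\ J^{-0.39}\}, \quad \sig\le t'\le t .
\ee
Then $\int_\sig^tdt'/x_\sig=o(1)$. A chain started within distance $1$ of $x_\sig$, at some time in $[\sig,t]$, satisfies up to time $t$ with high probability
\be \label{C3}
|X^{2/3}-x_\sig^{2/3}| \ \le \ \min\{J^{-0.16},\ o(1)x_\sig^{2/3}\}.
\ee
\end{lem}
\begin{proof}
By (\ref{B3}) the integral is at most $CK'^{-1/3}/\del+CJ^{0.08}$. The process $X^{2/3}$ has drift $\frac23(u-X^{-1/3})+O(1/X)$, and its martingale part $Y$ has quadratic variation $O(X^{-1/3})\,dt$. Stop it when $X/x_\sig$ leaves $[1/2,2]$. By (\ref{A3}) and Gronwall's inequality the LHS of (\ref{C3}) is at most $C+C\sup|Y|$. Applying (\ref{C2}) on dyadic time intervals and using (\ref{B3}), we see that at time $t'$ this is
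\[
\lessapprox \ 1+(t'-\sig)^{1/4}+J^{0.097}(t'-\sig)^{1/2}.
\]
This implies (\ref{C3}), and in particular the stopping does not occur.
\end{proof}

Let $\xi_f=x_f(t_1)$ and $\Delta=\del T_1T_2^{1/3}$. From (\ref{H1}) we have $\Delta\asymp\del^{4/3}T_2$.

\begin{proposition}
We have $t^\sharp>t_1$ and $n(t_1)\sim N_0$, and $\xi_f\sim u(t_1)^{-3}\sim T_2$. Uniformly for $y\in\R$, the number of large clusters with size at least $\xi_f-y$ at time $t_1$ is
\be \label{D3}
(1+o(1))JT_1\,\cN\left(\frac{y+O(J^{-0.37})}{\Delta}\right)+O(J^{25}).
\ee
\end{proposition}
\begin{proof}
Let $t_c\ge t_0$ be the first time at which $u=\del/20$. Up to time $\min(t_c,t_1)$ we have
\[
x_\sig(t)^{2/3} \ = \ K'^{2/3}+\left(\tfrac23+o(1)\right)\int_\sig^tu(t')\,dt',
\]
so Lemma 3.1 applies.

Fix $\tau_0\ge2$ and consider $t\le\tau_0T_1$. By (\ref{G2}), (\ref{H2}) we have $n(t)\le CJT_1$. Hence $\cM=O(\del^3)$, and (\ref{I2}) gives $\del-u=\cM/\chi+o(\del^3)$. In particular $t_c/T_1\ra\infty$. Moreover
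\[
\cM(t) \ = \ \int_0^t\left[\tfrac23\del(t-\sig)\right]^{3/2}dn(\sig)+o(\del^3).
\]
It follows from (\ref{H1}), (\ref{G2}), (\ref{H2}) that $\phi(\tau)=\cM(\tau T_1)/\chi z_s\del^3$ satisfies
\[
\phi(\tau) \ = \ \int_0^\tau(\tau-\sig)^{3/2}e^{-\phi(\sig)}\,d\sig+o(1).
\]
By Gronwall's inequality $e^{-\phi}\ra j$ uniformly on $[0,\tau_0]$. Using (\ref{H2}) again, and $n(J^{-0.05})\le J^{0.94}$, we obtain
\be \label{E3}
n(t) \ = \ (1+o(1))JT_1\cN(t/T_1) \quad\text{uniformly for } J^{-0.15}\le t\le\tau_0T_1 .
\ee
For $2T_1\le t\le t_c$ the clusters created before $T_1$ have mass at least $c\del^3(t/T_1)^{3/2}$. Hence $t_c\le C\del^{-4/3}T_1$, and by (\ref{G2}) the rate of creation is at most $CJ\exp[-c(t/T_1)^{3/2}]$. Letting $\tau_0\ra\infty$, we conclude that $n(t_c)\sim N_0$.

Now consider $t_c\le t\le t_1$, for as long as $-J^{1/3}\le u\le\del/10$. By (\ref{G2}), (\ref{H2}) the newly created large clusters are negligible. If $\sig\le\tau_0T_1$ then $x_\sig(t_c)^{2/3}\gtrapprox J^{-0.4}$, and by (\ref{A3}) this quantity subsequently decreases by at most $J^{-0.31}$. So Lemma 3.1 still applies, whence $R\gtrapprox J^{0.4}$ and $N/R\lessapprox J^{0.2}$. By (\ref{I2}), $U$ decreases at rate at least $cRU$ when $U\ge J^{0.19}$, and it cannot fall below $-CJ^{0.38}$. The assumed bounds on $u$ therefore persist, as do those defining $t^\sharp$. Also $u=o(\del)$ for $t\ge J^{-0.45}$, so $\cM\sim m$ at these times.

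For $J^{-0.15}\le\sig\le\tau_0T_1$ the difference $x_f^{2/3}-x_\sig^{2/3}$ is $(\frac23+o(1))\del\sig$ at time $\sig$. By (\ref{A3}) and Lemma 3.1 it changes later only by a factor $1+o(1)$. A cluster which becomes large before time $\sig$ ends above $x_\sig$, up to the error (\ref{C3}). One which becomes large after time $\sig$ ends below $x_\sig$ up to this error, by monotone coupling with a chain started on $x_\sig$. The same holds with $x_f$ in place of $x_\sig$. Since $\cM\sim m=N_0T_2$ and $\del T_1\ll T_2^{2/3}$, we conclude that $x_f\sim T_2$ and $N/R\sim T_2^{-1/3}$ on $[J^{-0.45},t_1]$. Then (\ref{I2}) gives $u(t_1)\sim T_2^{-1/3}$.

Finally $\xi_f-x_\sig(t_1)=(1+o(1))\Delta\sig/T_1$, and the error (\ref{C3}) corresponds to an error $\lessapprox J^{-0.36}$ in size. So (\ref{D3}) follows from (\ref{E3}) and the concavity of $\cN$ on $[0,\infty)$, on letting $\tau_0\ra\infty$.
\end{proof}

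\section{Approximation by a transport equation}
For $t\ge t_1$ let $\Phi(\xi,t)$ be the solution of $dx/dt=V(x,t)$ with $x(t_1)=\xi$, for as long as it is positive. Let $F(\cdot,t)$ be the inverse function, and put $\xi_0(t)=F(0,t)$. We call $F(x,t)$ the {\it label} of $x$. Primes on $V$ denote derivatives in $x$.

Put $t_2=J^{-0.63}$ and $f(t)=F_x(x_f(t),t)$. The variance accumulated by the label of a cluster near the front is
\be \label{A4}
\Sigma^2 \ = \ \int_{t_1}^{t_2}f(t)^2\left[(2z_s+u(t))x_f(t)^{1/3}+1\right]dt .
\ee
If this is undefined, or lies outside $[\del T_2^{4/3},T_2^{4/3}/\del]$, we set $\Sigma=T_2^{2/3}$ instead. We shall see that this does not happen. In either case $\Sigma\approx J^{-0.4}$. With $G$ a standard normal variable, define
\be \label{B4}
w_0(\xi)=JT_1\,E\left[\cN\left(\frac{\xi_f-\xi+\Sigma G}{\Delta}\right)\right], \qquad \hat w(x,t)=w_0(F(x,t)),
\ee
and put $\hat N=\hat w(0,t)$, $\hat R=\frac13\int_0^\infty x^{-2/3}\hat w\,dx$ and $\La=m/\hat N$. Our goal is to show that $\hat w$ approximates the number $w(x,t)$ of large clusters with size at least $x$.

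The function $\cN$ is log concave, and hence so is $w_0$. We use $\psi=-\log(w_0(\xi)/N_0)$ as an alternative label and write $\eta_0=d\xi/d\psi$. Recall that $\cN(\tau)\sim\tau$ as $\tau\downarrow0$ and that $\Sigma\ll\Delta$. Near a level $\psi\ge1/4$, after an affine change of $\xi$, the function $w_0$ is therefore asymptotic to a multiple of one of
\be \label{C4}
\cN(-\xi), \qquad (-\xi)_+, \qquad E[(G-\xi)_+], \qquad e^{-\xi}.
\ee
The four cases are $\psi=O(1)$, $\Sigma\ll\Delta e^{-\psi}\ll\Delta$, $\Delta e^{-\psi}\asymp\Sigma$ and $\Delta e^{-\psi}\ll\Sigma$. By log concavity the derivatives also converge. In the last case $\eta_0\sim\Sigma^2/(\xi-\xi_f)$. Hence for $1/4\le\psi\le C\del^{-2}$,
\be \label{D4}
\begin{gathered}
\eta_0(\psi+1)\asymp\eta_0(\psi)\approx\Delta e^{-\psi}+\Sigma, \qquad |\xi-\xi_f|\lessapprox\Delta e^{-\psi}+\Sigma,\\
\eta_0(\psi)\asymp\xi_f-\xi\asymp\Delta e^{-\psi} \quad\text{if } \Delta e^{-\psi}\gg\Sigma .
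\end{gathered}
\ee

Suppose that $u>0$. Then $V'>0$, $V''<0$ and $V'''>0$, so $\Phi$ is concave in $\xi$. Let $a$ be the distance from $x=\Phi(\xi,\cdot)$ to a trajectory on its left. Since $V(x)-V(x-a)\ge aV'(x)+\frac12a^2|V''(x)|$, we have
\be \label{E4}
\frac{d}{dt}\frac{\Phi_\xi}{a} \ \le \ -\frac12|V''(x)|\,\Phi_\xi .
\ee
Taking the trajectory which reaches $0$ at time $t$, we see that $-\Phi_{\xi\xi}/\Phi_\xi=\int_{t_1}^t|V''|\Phi_\xi\,dt'\le2/(\xi-\xi_0(t))$. Thus
\be \label{F4}
1 \ \le \ \frac{\Phi_\xi(\xi,t)}{\Phi_\xi(\xi',t)} \ \le \ \left(\frac{\xi'-\xi_0(t)}{\xi-\xi_0(t)}\right)^2, \quad \xi_0(t)<\xi<\xi' .
\ee
This is the Koebe principle for maps whose Schwarzian derivative has a sign \cite{ms}. The Schwarzian derivative was used for the LSW model in \cite{vel2}.

Let $x(\psi,t)$ be the position of the label $\psi$, and put $\eta=\pa x/\pa\psi=\Phi_\xi\eta_0$. Let $\psi_0(t)$ be the label at the origin, so $\La=T_2e^{\psi_0}$. The function $x(\cdot,t)$ is concave and increasing. Hence the quantities $\int\hat w\,dx/\hat N$, $(\hat R/\hat N)^3$ and $x(\psi_0+1,t)$ are comparable, with absolute constants. Choose an absolute constant $C_0$ large in terms of these. Let $t^*\le t^\sharp$ be the largest time such that on $[t_1,t^*]$,
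\be \label{G4}
\frac m2\le\int_0^\infty\hat w\,dx\le2m, \qquad \frac1{C_0}\le u\La^{1/3}\le C_0 .
\ee
By Proposition 3.1 we have $t^*>t_1$. On $[t_1,t^*]$ we have $x(\psi_0+1,t)\asymp\La$, whence
\be \label{H4}
\frac{d\psi_0}{dt}=\frac1{\eta(\psi_0,t)}\le\frac C\La, \qquad \La\le C(T_2+t), \qquad \psi_0\le C\del^{-2}.
\ee

\begin{lem}
The following hold on $[t_1,t^*]$.

(a) If $\eta(\psi_0+1,t)\ge\kappa\La$ at some time, then $\psi_0$ increases by $1/2$ within a further time $C\La\log(C/\kappa)$.

(b) If $\psi_0(t)\ge1/2$, then $\eta(\psi,t)\asymp\La$ for $\psi_0\le\psi\le\psi_0+1$.

(c) $\La\asymp T_2+(t-t_{1/2})_+$, where $t_{1/2}\le CT_2\log(1/\del)$ is the time at which $\psi_0=1/2$.
\end{lem}
\begin{proof}
Follow the label which equals $\psi_0+1$ at the given time. Until $\psi_0$ has increased by $1/2$, its position is $O(\La)$, so $\eta$ grows at relative rate $V'\ge c/\La$. By concavity $\eta\le C\La$ throughout. This proves (a).

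For (b) put $\psi=\psi_0(t)$, and let $t'<t$ be the time at which $\psi_0=\psi-1/4$. By (\ref{D4}), (\ref{F4}) the distortion $\log[\eta(\psi)/\eta(\psi+1)]$ is bounded at time $t'$. Its time derivative is $V'(x(\psi))-V'(x(\psi+1))$. On $[t',t]$ the gap $d=x(\psi+1)-x(\psi)$ is at most $C\La$ and grows at relative rate at least $c/\La$. Hence $\int_{t'}^td\le C\La^2$.

Fix $c_1'>0$ so small that $V\le-1/2$ for $x\le c_1'\La(t)$ during $[t',t]$. While $x(\psi)\ge c_1'\La(t)$, the distortion grows at rate at most $Cd/\La^2$. Afterwards $x(\psi)$ moves to the origin with speed at least $1/2$, and the distortion grows by at most $C\La^{-1/3}\int_0^{c_1'\La}x^{-2/3}dx\le C$. So it is bounded at time $t$. Since $\eta(\psi+1)\le x(\psi+1)\le\eta(\psi)$ at that time, (b) follows.

Part (c) follows from (a), (b), (\ref{H4}) and the fact that $\eta(\psi_0+1,t_1)\asymp\Delta$.
\end{proof}

For a large cluster let $\xi_t=F(X_t,t)$, frozen at the time of death. Since $F(1,t)$ increases with $t$, for $x\ge2$ the cluster is alive with $X_t\ge x$ precisely when $\xi_t\ge F(x,t)$. By (\ref{G2}), (\ref{H2}) the clusters which become large after $t_1$ are negligible. By (\ref{D3}) so are those with $\xi_{t_1}>\xi_f+CJ^{-0.37}$. We discard both families.

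\begin{lem}
With high probability one has $X_t\le J^{-0.02}\La(t)$ on $[t_1,t^*]$, and
\be \label{I4}
|\xi_t-\xi_{t_1}|\lessapprox J^{-0.4} \ \text{ for } t\le t^*, \qquad |\xi_t-\xi_{t_2}|\lessapprox J^{-0.36} \ \text{ for } t_2\le t\le t^* .
\ee
\end{lem}
\begin{proof}
Put $\xi^*=\xi_f+J^{-0.41}$, $\la=T_2^2/\La+\Sigma$ and $\Gamma=1+J^{-0.41}/\la$. If $\xi_1$ corresponds to $\psi_0+1$, then (\ref{D4}) gives $(\xi^*-\xi_0)/(\xi_1-\xi_0)\lessapprox\Gamma$. By concavity, (\ref{F4}) and Lemma 4.1(b),
\be \label{J4}
\Phi(\xi^*,t)\lessapprox\Gamma\La, \qquad F_x(x,t)\lessapprox\Gamma^2\la/\La \quad\text{for } x\le\Phi(\xi^*,t).
\ee
When $\psi_0\le1/2$ the second bound holds simply because $F_x\le1$.

Cut time into $O(\del^{-2})$ intervals, on each of which $\psi_0$ increases by at most $1/2$. By Lemma 4.1 each has length $\lessapprox\La$. Stop the chain if its label exceeds $\xi^*$, and let $Y$ be its martingale part. By (\ref{C2}), (\ref{J4}) the oscillation of $Y$ on one interval is $\lessapprox\Gamma^{1/6}\La^{2/3}$.

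Let $t'<t''$ lie in one interval, and let $x(\cdot)$ be the trajectory of $V$ with $x(t'')=X_{t''}$. Since $V$ is increasing, $|x(t')-X_{t'}|$ is at most the oscillation of $Y$. To see this, integrate both equations from $t'$ to the first time at which $x-X$ vanishes or changes sign. As $\xi_{t''}=F(x(t'),t')$, we obtain
\[
|\xi_{t''}-\xi_{t'}| \ \lessapprox \ \Gamma^{13/6}\la\La^{-1/3} \ \lessapprox \ T_2^2\La^{-4/3}+J^{-0.23}.
\]
We sum over the intervals, using $\La\ge T_2$ and $\La(t_2)\asymp t_2$. This gives (\ref{I4}), and shows that the label never reaches $\xi^*$. The bound on $X_t$ follows from (\ref{J4}), since $\Gamma\lessapprox J^{-0.01}$.
\end{proof}

\begin{lem}
Assume $t^*\ge t_2$. Then $\Sigma$ is given by (\ref{A4}) and $\Sigma\asymp T_2^{2/3}$. Each cluster can be coupled to a standard normal variable $G$, independent of $\xi_{t_1}$, so that with high probability
\be \label{K4}
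\xi_t-\xi_f \ = \ (1+o(1))(\xi_{t_1}-\xi_f)+\Sigma G+O(J^{-0.37}), \quad t_2\le t\le t^* .
\ee
\end{lem}
\begin{proof}
For $t\le t_2$ we have $\Delta e^{-\psi_0}\gtrapprox J^{-0.57}\gg\Sigma$. So by (\ref{D4}) and concavity, $x_f\asymp\La$. Hence $f\le\exp[-c(t-t_1)/T_2]$ for $t\le t_{1/2}$, and $f\ge c$ for $t\le t_1+T_2$. For $t_{1/2}\le t\le t_2$ we have $f\le C\Delta T_2/\La^2$, by (\ref{D4}), (\ref{F4}) and Lemma 4.1(b). It follows that the integral (\ref{A4}) is $\asymp T_2^{4/3}$.

If $|\xi_{t_1}-\xi_f|\ge J^{-0.41}/2$, then (\ref{K4}) follows from (\ref{I4}) with any independent $G$. Otherwise the label stays within $J^{-0.41}$ of $\xi_f$. For $t\le t_2$ we have $\Phi_\xi\lessapprox(\La/T_2)^2$ on this range, by concavity, whence $|X-x_f|\lessapprox J^{-0.47}$. We linearize $V$ at $x_f$ and use $df/dt=-V'(x_f)f$. Since $f\le1$ and $\int\La^{-2}dt\lessapprox J^{0.6}$, we obtain
\be \label{L4}
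f(t_2)[X_{t_2}-x_f(t_2)] \ = \ \xi_{t_1}-\xi_f+\int_{t_1}^{t_2}f\,dY+O(J^{-0.35}).
\ee
By (\ref{F4}) the LHS differs from $\xi_{t_2}-\xi_f$ by $O(J^{-0.26})$.

Write the upward and downward jumps as two independent unit Poisson processes, run with the clocks $\int a_Xc_1\,dt$ and $\int b_X\,dt$. By the Koml\'os-Major-Tusn\'ady theorem \cite[Chapter 7]{ek}, a unit Poisson process $P$ can be coupled to a Brownian motion $B$ so that $\sup_{s\le S}|P(s)-s-B(s)|\le C\log S+y$ with probability at least $1-Ce^{-cy}$. Replacing $X$ by $x_f$ changes the clocks by at most
\[
C\int_{t_1}^{t_2}|X-x_f|\La^{-2/3}dt \ \lessapprox \ J^{-0.68}.
\]
By the modulus of continuity of Brownian motion, $Y$ is with high probability uniformly within $J^{-0.35}$ of a Gaussian martingale. The variance rate of this martingale is the bracket in (\ref{A4}). As $f$ is monotone and bounded by $1$, integration by parts gives $\int f\,dY=\Sigma G+O(J^{-0.35})$. Now (\ref{K4}) follows from (\ref{I4}), (\ref{L4}).
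\end{proof}

\begin{proposition}
We have $t^*=t^\sharp=J^{-1.1}$. Uniformly on $[t_1,J^{-1.1}]$,
\be \label{M4}
\sup_{x\ge0}|w-\hat w|=o(\hat N), \quad \int_0^\infty|w-\hat w|\,dx=o(m), \quad \int_0^\infty\hat w\,dx\sim m, \quad u\sim\frac{\hat N}{\hat R}.
\ee
\end{proposition}
\begin{proof}
We first show that on $[t_1,t^*]$,
\be \label{N4}
|w(x,t)-\hat w(x,t)| \ \le \ o(1)\hat w(x,t)+J^{0.1}\hat N(t), \quad x\ge0 .
\ee
It suffices to take $x\ge2$, since $\hat w(2,t)\sim\hat N$. For $t\le t_2$ we use (\ref{D3}), (\ref{I4}) and the fact that $\cN$ has Lipschitz constant $1$. The additive error is $\lessapprox J^{-0.4}JT_1/\Delta\approx J^{0.8}$, whereas $\hat N\gtrapprox J^{0.63}$. For $t\ge t_2$, (\ref{D3}) and (\ref{K4}) give
\[
w(x,t) \ = \ (1+o(1))\,w_0\left(F(x,t)+O(J^{-0.37})\right)+O(J^{25}).
\]
By (\ref{D4}) the logarithmic derivative of $w_0$ is $\lessapprox J^{0.4}$ wherever $w_0\ge J^{25}$. This proves (\ref{N4}).

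Sizes above $J^{-0.02}\La$ contribute negligibly to $w$ by Lemma 4.2, and to $\hat w$ by log concavity. So (\ref{N4}) implies the first two statements in (\ref{M4}), and also $N\sim\hat N$, $R\sim\hat R$. Since $u=o(\del)$, (\ref{I2}) gives $\cM\sim m$, which is the third statement.

By (\ref{I2}), $U$ relaxes to $N/R+O(J^{0.38})$ on the time scale $1/R\approx\La^{2/3}$. By (\ref{G4}), (\ref{H4}) the ratio $\hat N/\hat R$ changes by a factor $1+o(1)$ during any time $o(\La)$. Also $J^{0.38}=o(\La^{-1/3})$, because $\La\le CJ^{-1.1}$. As $u\sim\hat N/\hat R$ at time $t_1$, this relation holds on $[t_1,t^*]$.

We have now obtained strict inequalities in (\ref{G4}), if $C_0$ was chosen large enough. Since $n\lessapprox J^{0.6}$ and $\cM\sim m$, the inequalities defining $t^\sharp$ are also strict. Hence $t^*=t^\sharp=J^{-1.1}$.
\end{proof}

\section{Rigidity of solutions to the LSW model}
Let $\ve\in\{0,1\}$, and put $f_1(\xi)=(-\xi)_+$ and $f_0(\xi)=e^{-\xi}$. We consider solutions to (\ref{D1}) on $0<t<\infty$ of the form $w(\Phi(\xi,t),t)=f_\ve(\xi)$, $\xi>\xi_0(t)$, with the following properties.
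\begin{enumerate}
\item[(i)] $\theta$ is continuous, $\theta\asymp t^{-1/3}$, and $1/\theta$ is the mean of $x^{1/3}$ for the distribution with tail $w(\cdot,t)/w(0,t)$.
\item[(ii)] $\Phi(\xi,\cdot)$ is a trajectory of $V=\theta x^{1/3}-1$, $\Phi(\xi_0(t),t)=0$, and (\ref{F4}) holds.
\item[(iii)] $f_\ve(\xi_0(t))\asymp1/t$. If $f_\ve(\xi_1)=f_\ve(\xi_0)/e$, then $\Phi\asymp(\xi_1-\xi_0)\Phi_\xi\asymp t$ at $\xi_1$.
\end{enumerate}
Note that $\xi_0(t)\ra-\infty$ as $t\ra0$. So by (\ref{F4}), $\Phi(\cdot,t)$ is asymptotically affine on bounded sets of labels as $t\ra0$. We write $\psi=-\log f_\ve(\xi)$ and $Z=\psi-\psi_0(t)$.

Let $M(t)$ be the end of the support of $w(\cdot,t)$. If $\ve=1$ then $M=\Phi(0,t)\asymp t$. If $\ve=0$ then $\Phi(\xi,t)\le Ct(1+Z)\ra0$ as $t\ra0$, so $\Phi^{2/3}\le\frac23\int_0^t\theta$, and again $M\asymp t$. In both cases $M$ is a trajectory of $V$. We introduce the variables
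\be \label{A5}
ds=\frac{dt}M, \quad \kappa=\theta M^{1/3}, \quad \al=\frac23\kappa-1, \quad r=\left(\frac xM\right)^{1/3}, \quad y=\frac1{1-r^2}.
\ee
A similar change of variable, which also makes the term containing $\kappa$ linear, is used in \cite{cn,cd1}. Here $s$ ranges over $\R$, and $dM/dt=\kappa-1$. Along a trajectory,
\be \label{B5}
\frac{dy}{ds}=\al y-g(y), \qquad g(y)=\frac23y^2\left[\left(1-\frac1y\right)^{-1/2}-1-\frac1{2y}\right]=\frac14+\frac5{24y}+\cdots .
\ee
All coefficients of this power series in $1/y$ are positive. Hence $g$ is decreasing and convex on $(1,\infty)$. The function $-yg'(y)/g(y)$ is the mean exponent in the series, and so it is decreasing as well.

\begin{lem}
There is a function $A(s)\asymp1$ with $dA/ds=\ve+\al A$, such that $v=y/A$ satisfies for each fixed label $\psi$
\be \label{C5}
v\ra\infty, \qquad \frac{v_\psi}{\ve v+1/4}\ra1 \qquad\text{as } s\ra-\infty .
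\ee
\end{lem}
\begin{proof}
First let $\ve=1$. By (iii) and (\ref{F4}) we have $\Phi_\xi(0,t)\asymp t^2$. So $P=M/\Phi_\xi(0,t)\asymp1/t$, and $dP/ds=\al P$. The function $A(s)=P(s)\int_{-\infty}^sds'/P(s')$ is $\asymp1$ and solves the required equation. As $t\ra0$ we have $M-x\sim|\xi|\Phi_\xi(0,t)\ll M$ and $\Phi_\xi(\xi,t)\sim\Phi_\xi(0,t)$. Hence $y\ra\infty$ and $y_\psi/y\ra1$, which is (\ref{C5}).

Now let $\ve=0$, so $\psi=\xi$ and $\xi_0=\log t+O(1)$. Put $h=\Phi_\xi/t$. For $Z\ge1$ we have
\be \label{D5}
\frac c{Z^2}\le h\le\frac CZ, \qquad \int_0^th(\xi,t')\frac{dt'}{t'}\le\frac CZ .
\ee
The lower bound follows from (\ref{F4}) and (iii). The upper bound follows from concavity and $M\le Ct$. The integral bound follows from (\ref{E4}), since $|V''|\ge c/t^2$ and $\Phi_\xi/a\le1/Z$.

We next improve the upper bound. Let $B(Z)=Z^2\sup_th(\xi_0(t)+Z,t)$, and take $1\le W\le Z$. Since $V$ is concave, the ratio $h(\xi,t)/h(\xi,te^{-W})$ decreases in $\xi$. At $\xi=\xi_0(t)+W$ it is at most $CB(W)$, by the lower bound in (\ref{D5}). Hence $h(\xi,te^{-W})\ge c\,h(\xi,t)/B(W)$ at $\xi=\xi_0(t)+Z$. Inserting this in the integral in (\ref{D5}) gives
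\[
B(Z)\,\Gamma(Z)\le CZ, \qquad\text{where } \Gamma(Z)=\int_1^Z\frac{dW}{B(W)}.
\]
Thus $\Gamma'\ge\Gamma/CZ$. Since $\Gamma(2)\ge c$, there is $\nu>0$ with $\Gamma(Z)\ge cZ^\nu$ for $Z\ge2$. We conclude that $h\le CZ^{-1-\nu}$, and on integrating that $1/y\le CZ^{-\nu}$.

From (\ref{F4}) we also have $M-x\ge Z\Phi_\xi$. It follows that for fixed labels $\psi<\psi'$ the ratio $y_\psi(\psi)/y_\psi(\psi')$ tends to $1$ as $s\ra-\infty$. By (\ref{B5}), $d\log y_\psi/ds=\al-g'(y)$, whence
\[
\log\frac{y_\psi(\psi,s)}{y_\psi(\psi',s)} \ = \ \int_\psi^{\psi'}d\psi''\int_{-\infty}^sg''(y)\,y_\psi\,ds' .
\]
For $Z\ge1$ the integrand is positive and at most $Ch/y$. So by (\ref{D5}) the inner integral is $O(Z^{-1-\nu})$. Therefore $P(s)=\lim_{\psi\ra\infty}y_\psi$ exists, and $\log(y_\psi/P)=O(Z^{-\nu})$. At $Z=1$ we have $y_\psi\asymp1$ by (iii), so $P\asymp1$. Since $g'(\infty)=0$ we have $dP/ds=\al P$. We take $A=4P$.
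\end{proof}

\begin{proposition}
A solution with properties (i)-(iii) is the self-similar solution (\ref{E1}), with $k=5$ if $\ve=1$ and $k=2$ if $\ve=0$.
\end{proposition}
\begin{proof}
By (\ref{B5}) and Lemma 5.1, $dv/ds=-[\ve v+g(Av)]/A$. For a constant $a$ with $av>1$ we compute
\be \label{E5}
\frac d{ds}\log\frac{v_\psi}{\ve v+g(av)} \ = \ \frac{\ve v+g(Av)}{Av}\,\big[q(Av)-q(av)\big],
\ee
where
\[
q(y) \ = \ \frac{g(y)}{\ve v+g(y)}\left[1-\frac{yg'(y)}{g(y)}\right].
\]
For fixed $v$ the function $q$ is decreasing. By (\ref{C5}) the logarithm in (\ref{E5}) tends to $0$ as $s\ra-\infty$. Let $A_+=\sup A$ and $A_-=\inf A$. Taking $a=A_\pm$, and noting that $v$ decreases with $s$, we obtain
\be \label{F5}
\ve y+Ag(yA_+/A) \ \le \ y_\psi \ \le \ \ve y+Ag(yA_-/A),
\ee
where the second inequality requires $yA_->A$.

By (i) we have $1/\kappa=\int_0^1e^{-Z}dr$, where $Z=\int_1^ydy'/y_\psi$. Define the strictly increasing function
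\[
\mathcal R(a) \ = \ \int_0^1\exp\left[-\int_1^{1/(1-r^2)}\frac{dy}{\ve y+ag(y)}\right]dr .
\]
Since $A$ is bounded and $C^1$ on $\R$, there is a sequence of times along which $A\ra A_+$ and $dA/ds\ra0$. Along it $\kappa\ra\frac32(1-\ve/A_+)$. There is a similar sequence for $A_-$. Passing to the limit in (\ref{F5}), we find that
\[
\frac32\left(1-\frac\ve{A_+}\right)\mathcal R(A_+) \ \le \ 1 \ \le \ \frac32\left(1-\frac\ve{A_-}\right)\mathcal R(A_-).
\]
The second inequality implies $A_->\ve$, and $(1-\ve/a)\mathcal R(a)$ is strictly increasing for $a>\ve$. Hence $A_+=A_-$.

So $A$ and $\kappa$ are constant, and $M=t/k$ with $k=1/(\kappa-1)$. By (\ref{F5}), $w(x,t)/w(0,t)$ depends only on $x/M$. Equation (\ref{D1}) then gives (\ref{E1}). If $\ve=0$ then $\al=0$, so $k=2$. If $\ve=1$ then $\Phi_\xi(0,t)$ is a multiple of $t^{(k+1)/3}$. It is also $\asymp t^2$, so $k=5$.
\end{proof}

\section{Convergence to the self-similar solutions}
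\begin{proof}[Proof of Theorem 1.1(a)]
Fix a small $\sig>0$, and choose $\tau_0$ with $\cN(\tau_0)\ge(1-\sig)\cN(\infty)$. Let $d(t)$ be the distance between the trajectories with labels $\xi^-=\xi_f-\tau_0\Delta$ and $\xi^+=\xi_f+\Delta$. Let $t'$ be the first time at which $d=\sig T_2$.

The part of $\hat w$ beyond $\xi^+$ has number $o(N_0)$ and, by concavity of $\Phi$, mass $o(m)$. At least $(1-2\sig)N_0$ of the number lies between the two trajectories. The total mass is $(1+o(1))N_0T_2$. So up to time $t'$ both trajectories are $(1+O(\sig))T_2$. By (\ref{M4}) the same is true of $u^{-3}$, and a fraction $1-O(\sig)$ of the mass $m$ is in clusters of such size.

It follows that $d$ grows at relative rate $(1+O(\sig))/3T_2$. Since $\Delta\asymp\del^{4/3}T_2$, we obtain
\[
t' \ = \ (4+O(\sig))\,T_2\log(1/\del).
\]
Letting $\sig\ra0$ proves the first assertion.

Up to time $t'$ the integral of $|V''|d$ is $O(\sig)$, so $\Phi(\cdot,t')$ has bounded distortion on $[\xi^-,\xi^+]$. Hence $\eta(\psi_0+1,t')\ge c_\sig T_2$. By Lemma 4.1(a) we have $t'\le t_{1/2}\le t'+C_\sig T_2$. The second assertion now follows from Lemma 4.1(c) and (\ref{G4}).
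\end{proof}

\begin{proof}[Proof of Theorem 1.1(b),(c)]
It suffices to show that every sequence $\rho_n\downarrow\rho_s$, with times $t_n$ as in (b) or (c), has a subsequence along which (\ref{I1}) holds. We measure $x$ and $t$ in units of $t_n$, and put
\[
\theta_n(t)=t_n^{1/3}u(t_nt), \qquad w_n(x,t)=\frac{t_n}m\,\hat w(t_nx,t_nt).
\]
Since $t_n\le1/J$, the results of $\S4$ apply on every compact subset of $0<t<\infty$ for large $n$. By Lemma 4.1(c) we have $\La(t_nt)\asymp t_nt$ there.

The labels present at time $t_n$ have $\Delta e^{-\psi}\asymp\Delta T_2/t_n$, and $\Delta T_2/T_3\asymp\Sigma$ by Lemma 4.3. So in case (b) these labels are in the second regime of (\ref{C4}), and in case (c) they are in the fourth. After an affine change of label, $(t_n/m)w_0$ therefore converges locally uniformly to $f_1$ in case (b), and to $f_0$ in case (c).

By (\ref{H4}) and Lemma 4.1(b), the rescaled functions $\psi_0$ and $\Phi$ are locally uniformly Lipschitz. The $w_n(\cdot,t)$ are log concave with integral $1+o(1)$, so they have uniform exponential tails. Along a subsequence $w_n$ converges locally uniformly, and by (\ref{M4}) so does $\theta_n$. The limit solves (\ref{D1}). It has property (i) of $\S5$ by (\ref{G4}), (\ref{M4}), property (ii) by (\ref{F4}), and property (iii) by Lemma 4.1(b).

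By Proposition 5.1 the limit is the self-similar solution with $k=5$ in case (b), and with $k=2$ in case (c). We evaluate it at $t=1$ and use (\ref{M4}) to replace $\hat w$ by $w$. Since all clusters of size at least $K'$ are large, and $K'=o(t_n)$, this is (\ref{I1}).
\end{proof}

\begin{rem}
If $t_n\asymp T_3$, the same compactness argument yields a solution to (\ref{D1}) whose tail, as a function of the label, is a multiple of $E[(G-\xi)_+]$. By Theorem 1.1 and a diagonal argument, its rescaled profile tends to $W_5$ as $t\ra0$ and to $W_2$ as $t\ra\infty$. Thus the transition itself is described by the LSW model, and diffusion enters only through the tail.
\end{rem}

\end{document}
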